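\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\dist}{dist}

\begin{document}
\title{Density Blow-up at a No-slip Wall for the Compressible Navier--Stokes Equations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
In the whole space, and in domains with slip boundary conditions, compressible viscous flows of small energy exist globally and have bounded density. Whether this theory extends to the no-slip condition has been an open problem. We answer it in the negative, for every adiabatic exponent $\gamma>1$ and all physical viscosities.

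In any smooth bounded planar domain, for a generic positive continuous initial density and any $H^1_0$ initial velocity, every finite-energy weak solution has unbounded density on every time interval $(0,T)$. The data can be at rest and uniformly close to a constant. In three dimensions the same holds for solutions with Hoff's regularity.

We then construct strong solutions in a three-dimensional ball that blow up in finite time. They start from rest, with a density that contains vacuum and is arbitrarily small in $W^{1,q}$ for some $q>3$. Their velocity remains bounded. Both results come from separating the leading homogeneous term of a Green's function at a boundary point.
\end{abstract}

\tableofcontents

\section{Introduction}

Let $\Omega\subset\R^d$, $d\in\{2,3\}$, be a smooth bounded domain. We study the barotropic compressible Navier--Stokes equations
\begin{equation}\label{eq:NS}
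\left\{
\begin{aligned}
\partial_t\rho+\dv(\rho u)&=0,\\
\partial_t(\rho u)+\dv(\rho u\otimes u)+\nabla P&=\cL u:=\mu\Delta u+(\mu+\lambda)\nabla\dv u,
\end{aligned}
\right.
\end{equation}
with the initial and no-slip conditions
\[
(\rho,\rho u)|_{t=0}=(\rho_0,\rho_0u_0),\qquad u|_{\partial\Omega}=0.
\]
The pressure is $P=\rho^\gamma$. Throughout, $\gamma>1$, $\mu>0$ and $2\mu+d\lambda\ge0$, and we put $\nu:=2\mu+\lambda$.

Hoff \cite{H1} discovered that in $\R^d$ one can propagate an $L^\infty$ bound on the density without assuming any smoothness of it. This led to local solutions for bounded densities, and to global weak and classical solutions for data of small energy. The theory also works with slip boundary conditions. With the no-slip condition, the available results impose extra hypotheses on the density near the wall; see Subsection \ref{sec:previous}. We address the remaining question.
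\begin{center}
\fbox{\begin{minipage}{0.9\textwidth}
Under the no-slip condition, do data with bounded density and small energy generate a solution with bounded density? Are strong solutions with such data global?
\end{minipage}}
\end{center}

\subsection{Instantaneous loss of boundedness}

\begin{definition}
A \emph{weak solution} on $(0,T)$ is a distributional solution of \eqref{eq:NS} with the given initial data such that
\[
0\le\rho\in L^\infty_tL^\gamma_x\cap C_tL^1_x,\qquad u\in L^2_tH^1_0,\qquad \sqrt\rho\,u\in L^\infty_tL^2_x.
\]
We require the energy inequality. We also require that, after extension by zero, the continuity equation holds in $(0,T)\times\R^d$ in the distributional and renormalized senses.
\end{definition}

Global weak solutions exist when $\gamma>d/2$ (\cite{L}, \cite{F}). If $\rho$ is bounded, renormalization gives
\begin{equation}\label{eq:P}
\partial_tP+\dv(Pu)+(\gamma-1)P\dv u=0,\qquad P|_{t=0}=\rho_0^\gamma.
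\end{equation}
We choose coordinates in which $0\in\partial\Omega$ and the inner normal at $0$ is $e_d$. Write $x=(x',x_d)$ and $\cC:=\{x_d>|x'|\}$.

\begin{definition}
A nonnegative function $\rho_0\in L^\infty(\Omega)$ has a \emph{conical jump} if there are constants $\rho_+>\rho_-\ge0$ such that
\[
\rho_0(r\,\cdot)\to\rho_-+(\rho_+-\rho_-)\mathbf 1_{\cC}\quad\text{in }L^1_{\rm loc}(\R^d_+)\text{ as }r\to0.
\]
\end{definition}

An example is $1+\eps\mathbf 1_{\cC}$. Let $C_+(\overline\Omega)$ be the set of strictly positive continuous functions, with the uniform topology.

\begin{mainthm}[Instantaneous blow-up of the density]\label{thm:A}
There is a dense $G_\delta$ set $\mathcal G\subset C_+(\overline\Omega)$ with the following property. Suppose that $\rho_0\in\mathcal G$, or that $\rho_0$ has a conical jump. Let $u_0\in H^1_0(\Omega)$ and $T>0$.
\begin{itemize}
\item If $d=2$, every weak solution on $(0,T)$ satisfies $\|\rho\|_{L^\infty((0,T)\times\Omega)}=\infty$.
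\item If $d=3$, the same holds for every weak solution such that
\begin{equation}\label{eq:class}
\cL u-\nabla P\in L^m(0,T;L^q(\Omega))\quad\text{for some }m>1,\ q>3.
\end{equation}
\end{itemize}
\end{mainthm}

\begin{remark}
Let $\dot u:=\partial_tu+u\cdot\nabla u$. For $H^1$ initial velocity, solutions in Hoff's class have bounded density and satisfy $\sqrt\rho\,\dot u,\ \sqrt t\,\nabla\dot u\in L^2_tL^2_x$. Since $\|\rho\dot u\|_4\lesssim\|\sqrt\rho\,\dot u\|_2^{1/4}\|\nabla\dot u\|_2^{3/4}$, they satisfy \eqref{eq:class} with $q=4$ and $m<8/7$. Thus the data of Theorem \ref{thm:A} have no solution in this class, even locally in time. They include data with $u_0=0$ and $\|\rho_0-1\|_\infty$ arbitrarily small.
\end{remark}

Smooth data obey no uniform bound either.

\begin{mainthm}[Norm inflation near equilibrium]\label{thm:B}
Let $d=2$ and $\eps>0$. There is $\rho_0$ with $\rho_0-1\in C_c^\infty(\Omega)$ and $1\le\rho_0\le1+\eps$ such that every weak solution with data $(\rho_0,0)$ satisfies $\|\rho\|_{L^\infty((0,\eps)\times\Omega)}>1/\eps$.
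\end{mainthm}

Our starting point is the method of Choi \cite{Ch} for the two-dimensional Euler equations in a sector. There the Biot--Savart kernel is split at the vertex into its leading homogeneous term and a remainder. The coefficient of the leading term is an integral of the transported scalar, and it diverges logarithmically at resonant angles. Carrying this term through the flow map proves an instantaneous loss of H\"older regularity.

We apply the same splitting to the kernel of $P\mapsto\cL^{-1}\nabla P$. For this operator and bounded $P$, a smooth boundary point is already resonant. Near the origin,
\[
\cL^{-1}\nabla P(x)\approx x_d\int_{|y|>|x|}k(y)P(y)\,dy,\qquad k_d(y)=c_0\frac{|y|^2-d\,y_d^2}{|y|^{d+2}},\quad c_0>0.
\]
The leading term is not divergence free, so it changes the size of the transported quantity. Excess pressure near the normal compresses all smaller scales against the wall, at a rate proportional to the number of scales involved.

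\subsection{Finite-time blow-up of strong solutions}

We recall the local theory of Cho, Choe and Kim \cite{CCK}. Let $d=3$, $3<q\le6$, $0\le\rho_0\in W^{1,q}$ and $u_0\in H^2\cap H_0^1$. Assume that $\cL u_0-\nabla\rho_0^\gamma\in\sqrt{\rho_0}\,L^2$. Then there is a unique \emph{strong solution} on a maximal interval $[0,T^*)$. On compact subintervals it satisfies
\begin{equation}\label{eq:strong}
\rho\in C_tW^{1,q},\quad u\in C_t(H^2\cap H^1_0)\cap L^2_tW^{2,q},\quad \partial_tu\in L^2_tH^1_0,\quad\sqrt\rho\,\partial_tu\in L^\infty_tL^2.
\end{equation}

\begin{mainthm}[Blow-up from small data at rest]\label{thm:C}
Let $\Omega\subset\R^3$ be a ball. There are $q\in(3,6]$ and $0\le\rho_*\in W^{1,q}(\Omega)$ such that, for every sufficiently small $\ell>0$, the data $(\ell\rho_*,0)$ satisfy the compatibility condition and the strong solution has
\[
T^*\le3\ell^{-\gamma},\qquad\sup_{T^*/2<t<T^*}\|u(t)\|_{W^{1,4}}<\infty.
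\]
\end{mainthm}

If $\lambda<7\mu$, a strong solution with $T^*<\infty$ has $\limsup_{t\to T^*}\|\rho(t)\|_\infty=\infty$, by \cite{SWZ}. In this range the density in Theorem \ref{thm:C} therefore blows up, while the velocity stays H\"older continuous.

For the proof we take a truncation of $x_3^\alpha(x_3/|x'|)^\kappa$, with $0<\alpha\ll\kappa$, as the initial pressure. A normal compression multiplies this function by a constant and preserves its shape. As a result, the coefficient of the leading term obeys a Riccati inequality.

\begin{remark}
In Theorem \ref{thm:C}, the density contains vacuum and $q$ is close to $3$. We do not obtain blow-up from smooth, strictly positive densities. We also do not know whether \eqref{eq:class} can be removed from Theorem \ref{thm:A}.
\end{remark}

\subsection{Previous results}\label{sec:previous}

\subsubsection*{Solutions with bounded density}

Desjardins \cite{De} constructed local solutions with bounded density on the torus, for $\rho_0\in L^\infty$ and $u_0\in H^1$. Danchin and Mucha \cite{DM} obtained global ones for large bulk viscosity. Huang, Li and Xin \cite{HLX} proved that classical solutions of small energy in $\R^3$ are global, even with vacuum. The small-energy theory was extended to Navier and slip boundary conditions by Hoff \cite{H2} and by Cai and Li \cite{CL}. In these works the effective flux $\nu\dv u-P$ is more regular than the pressure.

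With the no-slip condition, this gain is not available up to the wall. Matsumura and Nishida \cite{MN} treated small $H^3$ perturbations of equilibrium. The results closest to our question are those of Perepelitsa \cite{Pe} and of Fan and Li \cite{FL}. The first gives Hoff solutions near equilibrium in a half-space, under a H\"older-type condition on the density at the boundary. The second allows interior vacuum, with a density that is positive and regular near the boundary. Our theorems show that hypotheses at the wall cannot simply be dropped.

\subsubsection*{Singularity formation}

Va\u\i gant \cite{V} produced unbounded densities using a singular external force. Xin \cite{X} proved the nonexistence of global smooth solutions with compactly supported density for the full system without heat conduction. Smooth imploding solutions of \eqref{eq:NS} in $\R^3$ were constructed in \cite{MRRS} and \cite{BCG}. They are driven by inertia, have unbounded velocity, and require restrictions on $\gamma$. In our examples inertia is negligible and $\gamma>1$ is arbitrary.

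\subsubsection*{Related methods}

Besides \cite{Ch}, we borrow several ideas from incompressible flow. The extraction of a logarithmically large linear flow goes back to Bahouri and Chemin \cite{BC} and to Kiselev and \v Sver\'ak \cite{KS}. Elgindi and Masmoudi \cite{EM} derived $L^\infty$ ill-posedness from the unboundedness of singular integrals. The time scale $1/\log(1/r)$ appears in the work of Elgindi and Jeong \cite{EJ} on corners of vortex patches. The small exponent $\alpha$ and the Riccati structure in Section \ref{sec:C} follow Elgindi \cite{E}. Proving the regularity of planar weak solutions through a linear problem is an idea used for inhomogeneous fluids in \cite{CDSV}. The estimates for $\dot u$ are Hoff's.

\subsection{Organization}
\begin{itemize}
\item Section \ref{sec:green} computes the leading term of the kernel at a boundary point.
\item Section \ref{sec:A} proves Theorems \ref{thm:A} and \ref{thm:B}.
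\item Section \ref{sec:C} proves Theorem \ref{thm:C}. It is independent of Section \ref{sec:A}.
\item Appendix \ref{sec:app} bounds the inertial term for Section \ref{sec:C}.
\end{itemize}

\subsection{Notation}
\begin{itemize}
\item We write $B_r=B_r(0)$, $\dist(x)=\dist(x,\partial\Omega)$ and $\|\cdot\|_p=\|\cdot\|_{L^p(\Omega)}$. The upper unit hemisphere is $S_+$, and $N$ is the Newton kernel, so that $\nabla N(x)=x/(|S^{d-1}||x|^d)$.
\item We put $\cB(v,\varphi):=\int_\Omega\big(\mu\nabla v:\nabla\varphi+(\mu+\lambda)\dv v\dv\varphi\big)$.
\item The inverse $\cL^{-1}$ has Dirichlet boundary conditions. We use the classical estimates $\|\cL^{-1}\nabla P\|_{W^{1,p}}\lesssim\|P\|_p$ and $\|\cL^{-1}G\|_{W^{2,p}}\lesssim\|G\|_p$ for $1<p<\infty$ \cite{ADN}.
\item The velocity of a solution is always decomposed as
\begin{equation}\label{eq:split}
u=v+w,\qquad v:=\cL^{-1}\nabla P,\quad w:=\cL^{-1}G,\quad G:=\cL u-\nabla P.
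\end{equation}
\end{itemize}

\section{Green's function near a no-slip wall}\label{sec:green}

For $y\in\Omega$, let $R(\cdot,y)$ solve $\cL R=0$ with boundary value $-\nu^{-1}\nabla N(\cdot-y)$. Set $K(x,y):=\nu^{-1}\nabla N(x-y)+R(x,y)$. For $P\in L^\infty(\Omega)$, the field $v=\cL^{-1}\nabla P$ satisfies
\begin{equation}\label{eq:rep}
v(x)=\int_\Omega K(x,y)P(y)\,dy,\qquad \dv v(x)=\frac{P(x)}\nu+\int_\Omega\dv_xR(x,y)P(y)\,dy.
\end{equation}

\begin{lemma}\label{lem:kernel}
For $0\le j\le3$,
\[
|\nabla_x^jK(x,y)|\lesssim|x-y|^{1-d-j},\qquad|\nabla_x^jR(x,y)|\lesssim(|x-y|+\dist(x))^{1-d-j}.
\]
\end{lemma}

\begin{proof}
We use the local elliptic estimate
\[
|\nabla^j\varphi(x)|\lesssim h^{1-j-d/2}\|\nabla\varphi\|_{L^2(\Omega\cap B_h(x))},\qquad j\ge1,
\]
valid when $\cL\varphi=0$ in $\Omega\cap B_h(x)$ and $\varphi=0$ on $\partial\Omega\cap B_h(x)$.

Let $h=|x-y|/4$, let $F\in C_c^\infty(\Omega\cap B_h(x))$ be a matrix field, and put $\varphi=\cL^{-1}\dv F$. Then
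\[
\Big|\int\nabla K(\cdot,y):F\Big|=|\dv\varphi(y)|\lesssim h^{-d/2}\|\nabla\varphi\|_2\lesssim h^{-d/2}\|F\|_2.
\]
Thus $\|\nabla K(\cdot,y)\|_{L^2(\Omega\cap B_h(x))}\lesssim h^{-d/2}$, and the local estimate gives the bound on $K$ for all $j\ge1$. For $j=0$, integrate $\nabla_xK$ along the ray from $x$ pointing away from $y$, until it meets $\partial\Omega$.

The bound on $R$ follows by subtraction when $|x-y|\ge\dist(y)/4$. For the other $x$, solve the Dirichlet problem for $R(\cdot,y)$ in the ball of radius $\dist(y)/2$ around $y$.
\end{proof}

Define $k^\Omega(y):=\partial_{x_d}K(0,y)$, so that $|k^\Omega(y)|\lesssim|y|^{-d}$. Since $K(\cdot,y)$ vanishes on $\partial\Omega$, Taylor's theorem gives, for $|y|\ge4|x|$,
\begin{equation}\label{eq:taylor}
|K(x,y)-x_dk^\Omega(y)|\lesssim\frac{|x|^2}{|y|^{d+1}},\qquad
|\nabla_xK(x,y)-k^\Omega(y)\otimes e_d|\lesssim\frac{|x|}{|y|^{d+1}}.
\end{equation}

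\begin{lemma}\label{lem:leading}
As $r\to0$, $r^dk^\Omega(rz)\to k(z)$ for every $z\in\R^d_+$, where
\begin{equation}\label{eq:k}
k'(z)=c_1\frac{z_dz'}{|z|^{d+2}},\qquad k_d(z)=c_0\frac{|z|^2-d\,z_d^2}{|z|^{d+2}},\qquad c_0=\frac{4\mu}{\nu(\nu+\mu)|S^{d-1}|},
\end{equation}
and $c_1$ is a constant. In particular, $\int_{S_+}k=0$.
\end{lemma}

\begin{proof}
Let $z^*=(z',-z_d)$ and $m=(\nu-\mu)/(\nu+\mu)$. If $f$ is harmonic, then $V=fe_d-mx_d\nabla f$ has $\Delta V=-2m\nabla\partial_df$ and $\dv V=(1-m)\partial_df$. Hence $\cL V=0$. Therefore
\[
\nu K_+(x,z):=\nabla N(x-z)-\nabla N(x-z^*)+2e_d\partial_dN(x-z^*)-2mx_d\nabla\partial_dN(x-z^*)
\]
is the half-space kernel: it has the required singularity and vanishes on $\{x_d=0\}$.

By Lemma \ref{lem:kernel}, the functions $r^{d-1}R(r\,\cdot,rz)$ are locally precompact in $C^2$ up to the boundary. Any limit has the same boundary values as the regular part of $K_+(\cdot,z)$. Their difference solves the homogeneous system, is $O(|x|^{1-d})$, and has gradient $O(|x|^{-d})$. It vanishes by the energy identity.

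It follows that $k(z)=\partial_{x_d}K_+(0,z)$. Its tangential components are multiples of $\partial_i\partial_dN(z)$, and $k_d(z)=\dv_xK_+(0,z)=2(1-m)\nu^{-1}\partial_d^2N(z)$.
\end{proof}

The coefficient of the leading term at the scale $r=e^{-s}$ is
\begin{equation}\label{eq:A}
A(s):=\int_{\Omega\setminus B_{e^{-s}}}k^\Omega(y)P(y)\,dy,\qquad s\ge0.
\end{equation}
We write $A(s,t)$ when $P$ depends on time.

\begin{lemma}\label{lem:bounded}
Let $|P|\le M$ and $r=e^{-s}$. Then $|A(0)|+|A'(s)|\lesssim M$. If $h\ge1$, $|x|\le hr$ and $\dist(x)\ge r/h$, then
\[
|v(x)-x_dA(s)|\lesssim_hMr,\qquad|\dv v(x)-A_d(s)|\lesssim_hM.
\]
\end{lemma}

\begin{proof}
The first claim follows from $|k^\Omega|\lesssim|y|^{-d}$. For the others, split the integrals in \eqref{eq:rep} at $|y|=4hr$. Apply Lemma \ref{lem:kernel} inside and \eqref{eq:taylor} outside, noting that $\dv_xR=\dv_xK$ for $x\ne y$.
\end{proof}

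\section{Instantaneous loss of boundedness}\label{sec:A}

\subsection{Regularity of planar weak solutions with bounded density}

\begin{lemma}\label{lem:reg}
Let $d=2$ and $u_0\in H^1_0$. If a weak solution on $(0,T)$ satisfies $\rho\le M$, then $G\in L^2((0,T)\times\Omega)$. Its norm is bounded in terms of $M$, $T$, $\|u_0\|_{H^1}$ and $\|\nabla u\|_{L^2_tL^2_x}$.
\end{lemma}

\begin{proof}
\textit{Step 1.} We begin with a linear estimate. Let $\eta\in(0,1)$, $b\in C_c^\infty((0,T)\times\Omega)$ and $f\in L^2_tL^2_x$. Let $Q\in H^1_tL^2_x\cap L^\infty_tW^{1,\infty}_x$ satisfy $|Q|\le M^\gamma$. Write $D=\partial_t+b\cdot\nabla$ and consider
\begin{equation}\label{eq:linear}
(\rho+\eta)DV-\cL V+\nabla Q=\rho f,\qquad V(0)=V_0\in H^1_0.
\end{equation}
This problem has a solution in $H^1_tL^2_x\cap L^2_t(H^2\cap H^1_0)$. Indeed, testing with $\partial_tV$ bounds this norm using only the upper and lower bounds of $\rho+\eta$. The method of continuity, starting from the coefficient $1$, therefore applies.

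To obtain a bound independent of $\eta$, test with $DV$. Put $E=\frac12\cB(V,V)-\int Q\dv V$ and $Y=\int(\rho+\eta)|DV|^2$. Integration by parts gives
\begin{equation}\label{eq:first}
E'+Y\le C\int|\nabla b|\big(|\nabla V|^2+|Q||\nabla V|\big)-\int DQ\,\dv V+\int\rho f\cdot DV.
\end{equation}
Now write $V=\cL^{-1}\nabla Q+\cL^{-1}((\rho+\eta)DV-\rho f)$ and apply Ladyzhenskaya's inequality to the gradient of the second term. We obtain
\[
\|\nabla V\|_4^2\lesssim1+(1+\|\nabla V\|_2)(Y^{1/2}+\|f\|_2).
\]
Consequently,
\[
E'+\tfrac12Y\lesssim(1+\|\nabla b\|_2^2)(1+\|\nabla V\|_2^2)+\|DQ\|_2^2+\|f\|_2^2.
\]
Since $E\ge c\|\nabla V\|_2^2-C$, Gr\"onwall's inequality bounds
\begin{equation}\label{eq:linbound}
\sup_t\|\nabla V\|_2^2+\int_0^T\big(Y+\|\cL V-\nabla Q\|_2^2\big)\,dt
\end{equation}
in terms of $M$, $T$, $\|V_0\|_{H^1}$ and the $L^2_tL^2_x$ norms of $\nabla b$, $DQ$ and $f$.

\medskip\noindent\textit{Step 2.} Extend $P$ and $u$ by zero, and let $Q_j=P*m_j$, where $m_j$ is a spatial mollifier. By \eqref{eq:P},
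\[
(\partial_t+u\cdot\nabla)Q_j(x)=\int P(y)(u(x)-u(y))\cdot\nabla m_j(x-y)\,dy-(\gamma-1)(P\dv u)*m_j(x).
\]
The $L^2$ norm of the right side is at most $CM^\gamma\|\nabla u\|_2$. Choose smooth compactly supported $b_j\to u$ in $L^2_tH^1_0$, so fast that $(b_j-u)\cdot\nabla Q_j\to0$ in $L^2_tL^2_x$. Let $V_j$ solve \eqref{eq:linear} with $(\eta,b,Q,f,V_0)=(1/j,b_j,Q_j,0,u_0)$. Along a subsequence, $V_j\to V$ weakly-$*$ in $L^\infty_tH^1_0$, and $\cL V-\nabla P$ satisfies the desired bound.

Let $\varphi\in C_c^\infty([0,T)\times\Omega)$. Testing the continuity equation with $V_j\cdot\varphi$ gives
\[
-\iint\rho V_j\cdot(\partial_t\varphi+u\cdot\nabla\varphi)-\int\rho_0u_0\cdot\varphi(0)
=\iint\big(\cL V_j-\nabla Q_j-j^{-1}DV_j+\rho(u-b_j)\cdot\nabla V_j\big)\cdot\varphi.
\]
The last two terms tend to zero by \eqref{eq:linbound}. We subtract the limit from the momentum equation. The difference $Z=u-V$ satisfies
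\begin{equation}\label{eq:Z}
\iint\rho Z\cdot(\partial_t\varphi+u\cdot\nabla\varphi)=\int_0^T\cB(Z,\varphi)\,dt.
\end{equation}

\medskip\noindent\textit{Step 3.} It remains to show that $Z=0$. We have $\rho Z\in L^\infty_tL^2_x$ and $u\in L^2_tL^4_x$. By density, \eqref{eq:Z} holds for $\varphi\in H^1_tL^2_x\cap L^2_tW_0^{1,4}$ with $\varphi(T)=0$. Given $f\in L^2_tL^2_x$, apply Step 1 backward in time, with $Q=0$, to solve
\[
-(\rho+j^{-1})D\varphi_j-\cL\varphi_j=\rho f,\qquad\varphi_j(T)=0,\qquad D=\partial_t+b_j\cdot\nabla.
\]
Then $\varphi_j$ is bounded in $L^2_tH^2$, and $j^{-1}D\varphi_j\to0$ in $L^2_tL^2_x$. By \eqref{eq:Z},
\[
\iint\rho Z\cdot f=\iint\rho Z\cdot\big((u-b_j)\cdot\nabla\varphi_j\big)-j^{-1}\iint Z\cdot D\varphi_j\longrightarrow0.
\]
Thus $\rho Z=0$. Now \eqref{eq:Z} says that $\cL Z=0$, so $Z=0$.
\end{proof}

\subsection{The flow at small scales}

For $n\in\mathbb N$, let $\cE_n$ be the set of initial densities of weak solutions on $(0,1/n)$, with any initial velocity, such that
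\[
\rho\le n,\qquad\|G\|_{L^2_tL^2_x}\le n\quad(d=2),\qquad\|G\|_{L^{1+1/n}_tL^{3+1/n}_x}\le n\quad(d=3).
\]

\begin{theorem}\label{thm:key}
A function with a conical jump does not belong to the $L^1(\Omega)$ closure of any $\cE_n$.
\end{theorem}

\begin{proof}
Suppose that a sequence of solutions as above has initial densities converging in $L^1$ to a function $\rho^\sharp$ with a conical jump. Put $P_\pm=\rho_\pm^\gamma$ and $P_*=P_-+(P_+-P_-)\mathbf 1_\cC$. Constants may depend on $n$.

\medskip\noindent\textit{Step 1.} We select a subsequence $(\rho_S,u_S)$, indexed by large integers $S$, such that $\|\rho_S(0)-\rho^\sharp\|_1\le e^{-2dS}$ and, for every $\tau>0$,
\begin{equation}\label{eq:wsmall}
\lim_{S\to\infty}\int_0^{\tau/S}\sup_{h\ge e^{-S}}h^{-d/2}\|\nabla w_S(t)\|_{L^2(\Omega\cap B_h)}\,dt=0.
\end{equation}
For $d=3$, \eqref{eq:wsmall} follows from $\|\nabla w\|_\infty\lesssim\|G\|_{3+1/n}$ and H\"older's inequality in time.

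For $d=2$, the inequality $\|f\|_S\lesssim\sqrt S\,\|f\|_{H^1}$ bounds the integrand by $C\sqrt S\,\|G_S(t)\|_2$. We may assume that, along the original sequence, $\|G(\cdot)\|_2$ converges weakly in $L^2(0,1/n)$ to some $g$. For each $S$, choose a member of the sequence so far out that
\[
\sqrt S\int_0^{\tau/S}\|G_S\|_2\,dt\le\sqrt\tau\,\|g\|_{L^2(0,\tau/S)}+\frac1S\qquad\text{for all integers }1\le\tau\le S/n.
\]
The right side tends to zero for fixed $\tau$, which proves \eqref{eq:wsmall}.

\medskip\noindent\textit{Step 2.} Let $A_S$ be the coefficient \eqref{eq:A} of $P_S$. For $\sigma\in[0,1]$ and $0\le\tau\le S/n$, set
\[
\cA_S(\sigma,\tau):=S^{-1}A_S(\sigma S,\tau/S).
\]
By Lemma \ref{lem:bounded}, $\cA_S$ and $\partial_\sigma\cA_S$ are uniformly bounded. The flow of the linear field $U_S(\tau,z)=z_d\cA_S(\sigma,\tau)$ has the form $F_Sz=(z'+z_d\beta_S,\,J_Sz_d)$, where
\begin{equation}\label{eq:flowS}
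\partial_\tau(\beta_S,J_S)=J_S\cA_S,\qquad(\beta_S,J_S)|_{\tau=0}=(0,1).
\end{equation}
On bounded time intervals, $\beta_S$ and $\log J_S$ are uniformly Lipschitz in $(\sigma,\tau)$. After passing to a subsequence, $F_S$ converges locally uniformly to a map $F$ with parameters $(\beta,J)$, defined for all $\tau\ge0$.

Fix $\sigma\in(0,1)$, let $r=e^{-\sigma S}$, and rescale by
\[
\tilde P_S(\tau,z):=P_S(\tau/S,rz),\qquad\tilde u_S(\tau,z):=(Sr)^{-1}u_S(\tau/S,rz).
\]
This pair solves \eqref{eq:P}, and $\tilde P_S(0)\to P_*$ in $L^1_{\rm loc}(\R^d_+)$. Lemma \ref{lem:bounded}, \eqref{eq:wsmall} and Poincar\'e's inequality for $w_S$ at the boundary give
\[
\tilde u_S-U_S\to0,\qquad\dv(\tilde u_S-U_S)\to0\qquad\text{in }L^1_{\rm loc}([0,\infty)\times\R^d_+).
\]
For $\varphi\in C_c^\infty(\R^d_+)$, put $\varphi_S=J_S^{\gamma-1}\varphi\circ F_S^{-1}$. For bounded $\tau$, these functions are supported in a fixed compact subset of $\R^d_+$, and
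\[
\frac d{d\tau}\int\tilde P_S\varphi_S=\int\tilde P_S\big((\tilde u_S-U_S)\cdot\nabla\varphi_S-(\gamma-1)\varphi_S\dv(\tilde u_S-U_S)\big).
\]
The right side tends to zero in $L^1_{\rm loc}([0,\infty))$. Hence, for every $\tau$,
\begin{equation}\label{eq:Plimit}
\tilde P_S(\tau)\overset{*}{\rightharpoonup}J^{-\gamma}P_*\circ F^{-1}.
\end{equation}
Since $\tilde P_S\le n^\gamma$, we deduce that
\begin{equation}\label{eq:Jlower}
J(\sigma,\tau)\ge\rho_+/n\qquad\text{for all }\sigma,\tau.
\end{equation}

\medskip\noindent\textit{Step 3.} We derive a closed equation for $F$. By Lemma \ref{lem:leading} and \eqref{eq:Plimit},
\[
A_S(\sigma S+1,\tau/S)-A_S(\sigma S,\tau/S)=\int_{\{e^{-1}<|z|<1\}\cap r^{-1}\Omega}r^dk^\Omega(rz)\tilde P_S(\tau,z)\,dz\longrightarrow\Theta(\beta,J),
\]
where
\[
\Theta(\beta,J):=(P_+-P_-)J^{-\gamma}\int_{S_+\cap F\cC}k\,dS.
\]
The constant part $P_-$ drops out because $k$ has mean zero. The integral of the left side over $(0,\sigma)$ is $\cA_S(\sigma,\tau)+O(1/S)$. By dominated convergence in \eqref{eq:flowS},
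\[
\partial_\tau(\beta,J)(\sigma,\tau)=J(\sigma,\tau)\int_0^\sigma\Theta\big(\beta(\sigma',\tau),J(\sigma',\tau)\big)\,d\sigma'.
\]

The function $\Theta$ is smooth for $J>0$, and its tangential components vanish at $\beta=0$ by symmetry. Gr\"onwall's inequality for $\sup_\sigma|\beta|$ gives $\beta\equiv0$. Then $S_+\cap F\cC$ is a cap centered at $e_d$ and strictly smaller than $S_+$. The function $k_d$ increases strictly with the polar angle and has mean zero on $S_+$, so $\Theta_d(0,J)<0$ for all $J>0$.

It follows that $\rho_+/n\le J\le1$. On this compact interval $\Theta_d(0,\cdot)\le-c<0$. Thus $J(\sigma,\tau)\le e^{-c\sigma\tau}$, which contradicts \eqref{eq:Jlower} for large $\tau$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:A}]
If a solution as in the statement has bounded density, then $\rho_0\in\cE_n$ for some $n$. For $d=2$ this is Lemma \ref{lem:reg}. Theorem \ref{thm:key} therefore settles the case of a conical jump.

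For the generic statement, it suffices to prove that $\cE_n\cap C_+(\overline\Omega)$ is nowhere dense. Suppose that it is dense in a ball of center $\bar\rho$ and radius $2\eps$. The function $\bar\rho+\eps\mathbf 1_\cC$ is an $L^1$ limit of elements of this ball, and hence of elements of $\cE_n$. It has a conical jump, contradicting Theorem \ref{thm:key}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:B}]
Take $\varphi_j\in C_c^\infty(\Omega)$ with $0\le\varphi_j\le1$ and $\varphi_j\to\mathbf 1_\cC$ in $L^1(\Omega)$. Suppose that each datum $(1+\eps\varphi_j,0)$ has a weak solution with $\rho\le1/\eps$ on $(0,\eps)$. By the energy inequality and Lemma \ref{lem:reg}, all these densities lie in a single $\cE_n$. This contradicts Theorem \ref{thm:key}.
\end{proof}

\section{Finite-time blow-up of strong solutions}\label{sec:C}

\subsection{Initial data and bootstrap assumptions}

Let $\Omega=\{\delta>0\}\subset\R^3$, where $\delta(x):=x_3-|x|^2$. This is a ball of diameter one, in which $\dist/2\le\delta\le\dist$ and $|\nabla\delta|\le1$. We work with
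\begin{equation}\label{eq:eps}
\partial_t\rho+\dv(\rho u)=0,\qquad\eps\rho\dot u+\nabla P=\cL u,\qquad(\rho,u)|_{t=0}=(\rho_*,0).
\end{equation}
If $\eps=h^2\ell^{\gamma+1}$, then $(\ell\rho,h\ell^\gamma u)(\ell^\gamma t,x/h)$ solves \eqref{eq:NS} in a ball of diameter $h$. It is therefore enough to treat \eqref{eq:eps} for small $\eps$.

We use the variables
\[
r=|x|,\qquad s=\log(1/r),\qquad\xi=|x'|,\qquad\theta=\xi/\delta.
\]
For $r\le1/2$ we have $\delta\le r\le2(\xi+\delta)$.

The parameters are chosen in the following order. First, $\kappa\in(0,1/20]$ is an absolute constant, fixed in \eqref{eq:kappa}. Next we choose $\vartheta$ small and $s_0\ge4$ large, then $\alpha$ small, and finally $\eps$ small. Unless stated otherwise, constants may depend on $\gamma,\mu,\lambda,\kappa,\vartheta,s_0$, but not on $\alpha$, $\eps$ or time. Set
\[
p:=\gamma+\kappa+\alpha,\qquad c_\kappa:=-\int_{S_+}k_3(z)\Big(\frac{z_3}{|z'|}\Big)^\kappa dS.
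\]
Both $-k_3$ and $(z_3/|z'|)^\kappa$ decrease strictly with the polar angle, and $k_3$ has mean zero. Hence $c_\kappa>0$.

Let $\chi$ be smooth, with $0\le\chi\le1$, $\chi=1$ on $[0,1]$ and $\chi=0$ on $[2,\infty)$. With $\beta:=5\alpha/(2\gamma)$, define
\[
\rho_*:=\big(c_\kappa^{-1}\alpha\,\delta^\alpha\theta^{-\kappa}\big)^{1/\gamma}\zeta^2,\qquad
\zeta:=\chi(8r)\,\chi\Big(\frac{\vartheta\theta}4\Big)\Big(1-\chi\Big(\frac{16\theta}{\vartheta r^\beta}\Big)\Big).
\]
Thus $\zeta=0$ for $r\ge1/4$, and
\begin{equation}\label{eq:zeta}
\zeta=1\quad\text{if }r\le1/8\text{ and }\vartheta r^\beta/8\le\theta\le4/\vartheta.
\end{equation}

\begin{lemma}
For some $q>3$, $\rho_*\in W^{1,q}(\Omega)$ and $\rho_*(0)=0$. Moreover, $\nabla\rho_*^\gamma\in\sqrt{\rho_*}\,L^2$.
\end{lemma}

\begin{proof}
On the support of $\zeta$ we have $\delta\approx r$, $r^{1+\beta}\lesssim\xi\le r$ and $|\nabla\zeta|\lesssim1/\xi$. Therefore
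\[
\rho_*\lesssim r^{(\alpha-\kappa\beta)/\gamma},\qquad|\nabla\rho_*|\lesssim r^{\alpha/\gamma}(r/\xi)^{\kappa/\gamma}\xi^{-1}.
\]
The integral of $|\nabla\rho_*|^q$ over a dyadic shell of radius $r$ is at most $Cr^{\,3-q+q\alpha/\gamma-\beta(q-2+\kappa q/\gamma)}$. At $q=3$ the exponent is at least $\alpha/(8\gamma)$, so it stays positive for $q$ slightly larger than $3$.

For the last claim we need $\nabla\rho_*^{\gamma-1/2}\in L^2$. Since $2\gamma-1>1$, this gradient is $O(1/\xi)$. The integral of $\xi^{-2}$ over the support is at most $C\int_0^1(1+\log(1/r))\,dr$.
\end{proof}

Let $(\rho,u)$ be the strong solution of \eqref{eq:eps} on $[0,T^*)$. By uniqueness, it is equivariant under rotations about the $x_3$-axis. Thus $u'$, $v'$ and $w'$ vanish on the axis, and the coefficient \eqref{eq:A} has the form $A(s,t)=-a(s,t)e_3$. Define
\[
\Lambda(s,t):=\int_0^ta(s,t')\,dt',\qquad\Phi(s,t):=\alpha e^{-\alpha s+p\Lambda(s,t)},
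\]
and compare the pressure with
\[
\Pi(t,x):=c_\kappa^{-1}\alpha\,\delta^\alpha\theta^{-\kappa}e^{p\Lambda(s,t)}=c_\kappa^{-1}\Phi\,(\delta/r)^\alpha\theta^{-\kappa},\qquad H:=P/\Pi.
\]
Initially $H=\zeta^{2\gamma}$. The pressure vanishes on the axis, where we set $H=0$.

In the next two subsections, $t_1<\min(T^*,3)$, and we assume that on $[0,t_1]$
\begin{equation}\label{eq:boot}
P=0\ \text{ for }r\ge\tfrac12,\qquad H\le2,\qquad|H-1|\le\vartheta\ \text{ for }s\ge s_0,\ \vartheta\le\theta\le\vartheta^{-1}.
\end{equation}

\subsection{The coefficient of the leading term}

Differentiating \eqref{eq:A} gives
\[
\partial_sa=\frac\Phi{c_\kappa}\int_{S_+\cap r^{-1}\Omega}\big(-r^3k_3^\Omega\,(\delta/r)^\alpha\theta^{-\kappa}H\big)(rz)\,dS(z).
\]
The integrand is $O(|z'|^{-\kappa})$, and $\theta(rz)=|z'|/(z_3-r)$. By Lemma \ref{lem:leading} and \eqref{eq:boot}, we can choose $\vartheta$, then $s_0$, and then $\alpha$ so that
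\begin{equation}\label{eq:as}
|\partial_sa|\le C\Phi\quad(s\ge0),\qquad|\partial_sa-\Phi|\le\Phi/10\quad(s\ge s_0).
\end{equation}
We introduce
\[
W:=\int_0^t\Phi\,dt',\qquad I:=1+\int_0^s\Phi\,ds',\qquad\psi:=\Phi/I.
\]

\begin{lemma}\label{lem:coef}
We have $t_1\le5/2$. For all $s\ge0$ and $t\le t_1$,
\begin{gather}
-C\alpha\le a\le\tfrac{11}{10}I,\qquad-C\alpha\le\Lambda\le\frac{22\alpha s}{9\gamma}+C\alpha,\label{eq:c1}\\
|\partial_s\Lambda|\le C\psi\le C\alpha,\qquad|\partial_s\log\Phi|+|\partial_s\log\psi|\le C\alpha,\label{eq:c2}\\
\partial_t\log\psi\ge I/3-p.\label{eq:c3}
\end{gather}
\end{lemma}

\begin{proof}
\textit{Step 1.} Since $a(0,t)=0$, \eqref{eq:as} gives $|\partial_t\Lambda|\le C\alpha\sup_{s\le s_0}e^{p\Lambda}$ for $s\le s_0$. As $t_1<3$ and $\alpha$ is small,
\begin{equation}\label{eq:outer}
|a|+|\Lambda|+W\le C\alpha\qquad(s\le s_0).
\end{equation}
For $s\ge s_0$ the function $a$ increases in $s$. This proves the lower bounds in \eqref{eq:c1}. Integrating \eqref{eq:as}, we also get
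\begin{equation}\label{eq:aI}
|a-(I-1)|\le(I-1)/10+C\alpha\le I/10.
\end{equation}

\medskip\noindent\textit{Step 2.} Fix $s_0\le s<\sigma$ and let $Z(t):=e^{-p\Lambda(s,t)}\int_s^\sigma\Phi(s',t)\,ds'$. By \eqref{eq:as},
\[
Z'=pe^{-p\Lambda(s,t)}\int_s^\sigma\Phi(s',t)\big(a(s',t)-a(s,t)\big)\,ds'\ge\frac{9p}{20}e^{p\Lambda(s,t)}Z^2.
\]
Since $Z$ is finite on $[0,t_1]$, it follows that $\frac{9p}{20}\int_0^te^{p\Lambda(s,t')}dt'\le1/Z(0)$. As $\sigma\to\infty$ we have $Z(0)\to e^{-\alpha s}$. Hence
\begin{equation}\label{eq:W}
W(s,t)\le\frac{20\alpha}{9p}\qquad(s\ge s_0).
\end{equation}
By \eqref{eq:outer}, $W(s_0,t_1)\ge(1-C\alpha)\alpha t_1$, and so $t_1\le5/2$. Integrating \eqref{eq:as} in time gives $|\partial_s\Lambda|\le CW$ for all $s$, and $\partial_s\Lambda\le\frac{11}{10}W$ for $s\ge s_0$. This completes the proof of \eqref{eq:c1}.

\medskip\noindent\textit{Step 3.} We have $\partial_tI=p\int_0^sa\,\partial_sI\,ds'$, so $-pI\le\partial_tI\le\frac{11}{20}pI^2$. Since $\partial_t\log\psi=pa-\partial_tI/I$, \eqref{eq:aI} yields
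\[
p\big(\tfrac7{20}I-1\big)\le\partial_t\log\psi\le3pI.
\]
The lower bound gives \eqref{eq:c3}. Hence $\partial_t(e^{pt}\psi)\ge\Phi/3$, and $W\le C\psi$. The upper bound gives $\psi\le\alpha+3pW\le C\alpha$. Finally, $\partial_s\log\Phi=-\alpha+p\partial_s\Lambda$ and $\partial_s\log I=\psi$, which proves \eqref{eq:c2}.
\end{proof}

By \eqref{eq:boot} and \eqref{eq:c1}, $P\lesssim r^{-C\alpha}\xi^{-\kappa}$, so $\|P\|_{12}\le C$. Lemma \ref{lem:inertia} shows that, for small $\eps$,
\begin{equation}\label{eq:g}
g(t):=\|\nabla w(t)\|_\infty\qquad\text{satisfies}\qquad\int_0^{t_1}g\,dt\le\alpha.
\end{equation}

\subsection{Estimates for the remainder}

\begin{lemma}\label{lem:vel}
Let $r\le1/2$, $\xi>0$ and $e=(x'/\xi,0)$. Then
\begin{gather}
\frac{|v+ax_3e_3|}r+\Big|\frac{v\cdot\nabla\delta}\delta+a\Big|+\Big|\dv v-\frac P\nu+a\Big|\le C\Phi,\label{eq:v1}\\
\frac{|v\cdot e|}\xi\le C\Phi(1+\theta^{-\kappa}),\qquad\kappa\,\frac{v\cdot e}\xi\le\frac\Pi\nu+C\Phi.\label{eq:v2}
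\end{gather}
\end{lemma}

\begin{proof}
The symbols $r,\xi,\delta,\Phi,\Pi$ refer to the point $x$. By \eqref{eq:boot} and \eqref{eq:c2},
\begin{equation}\label{eq:Py}
P(y)\lesssim\Phi\,e^{C\alpha|\log(|y|/r)|}\Big(\frac{\delta(y)}{|y'|}\Big)^\kappa.
\end{equation}
In particular, for small $\alpha$,
\begin{equation}\label{eq:Pint}
\int_{|y|\ge4r}\frac{rP(y)}{|y|^4}\,dy+\Big(r^{-3}\int_{|y|\le4r}P^4\,dy\Big)^{1/4}\lesssim\Phi.
\end{equation}

\medskip\noindent\textit{Step 1.} We prove \eqref{eq:v1}. For $|y|\ge4r$ we have \eqref{eq:taylor}. Expanding $K(\cdot,y)$ at the boundary point nearest to $x$ also gives
\[
K(x,y)\cdot\nabla\delta(x)/\delta(x)=k_3^\Omega(y)+O(r|y|^{-4}).
\]
By \eqref{eq:Pint}, this region produces the terms containing $a$, with errors $O(\Phi)$. The part $r<|y|<4r$ of the integral defining $a$ is $O(\Phi)$ as well.

For $|y|\le4r$, Lemma \ref{lem:kernel} and the boundary condition give
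\[
\frac{|K(x,y)|}\delta+|\dv_xR(x,y)|\lesssim\frac1{|x-y|^2(|x-y|+\delta)}.
\]
We must show that the integral of this kernel against $P$ is $O(\Phi)$. If $\delta\ge r/100$, this follows from H\"older's inequality and \eqref{eq:Pint}. If $\delta<r/100$, the same argument treats $|x-y|\ge r/10$. On the remaining set, $|y'|\ge r/3$ and $\delta(y)\le\delta+|x-y|$. By \eqref{eq:Py}, its contribution is at most
\[
C\Phi\,r^{-\kappa}\int_0^r(h+\delta)^{\kappa-1}\,dh\lesssim\Phi.
\]

\medskip\noindent\textit{Step 2.} If $\theta\ge1/100$, then $\xi\gtrsim r$, and \eqref{eq:v2} follows from \eqref{eq:v1}. Assume that $\theta<1/100$, so that $\delta\approx r$. Let $\hat x=(0,0,x_3)$ and $B=B_{\delta/4}(\hat x)$. By symmetry, $v(x)\cdot e=(v(x)-v(\hat x))\cdot e$.

The region $|y|\ge4r$ contributes $O(\xi\Phi)$ to this difference, by \eqref{eq:taylor} and $e\perp e_3$. For $|y|\le4r$, the gradient of $R(\cdot,y)$ on the segment $[\hat x,x]$ is $O(r^{-3})$. So is the gradient of $\nabla N(\cdot-y)$ when $y\notin B$. Therefore
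\begin{equation}\label{eq:newton}
\frac{v\cdot e}\xi=\frac1{\nu\xi}\int_Be\cdot\big(\nabla N(x-y)-\nabla N(\hat x-y)\big)P(y)\,dy+O(\Phi).
\end{equation}
Put $z=y-\hat x$. On $B$ we have $\delta(y)\le2\delta$ and $|y|\approx r$. Thus
\[
0\le P(y)\le2^{1+\kappa}e^{C\alpha}\,\Pi\,(\xi/|z'|)^\kappa.
\]
For $|z|\ge2\xi$,
\[
\xi^{-1}e\cdot\big(\nabla N(x-y)-\nabla N(\hat x-y)\big)=\frac{|z|^2-3(z\cdot e)^2}{4\pi|z|^5}+O(\xi|z|^{-4}).
\]
When integrated against $(\xi/|z'|)^\kappa$, the error here and the region $|z|\le2\xi$ contribute at most a constant $C_0$. By scaling, $C_0$ is absolute, uniformly in $\kappa\le1/20$. Also $\int_{2\xi}^\infty(\xi/h)^\kappa\,dh/h\le1/\kappa$. This proves the first bound in \eqref{eq:v2}. It also shows that $\kappa$ times the first term of \eqref{eq:newton} is at most $e^{C\alpha}m_\kappa\Pi/\nu$, where
\[
m_\kappa:=2^{1+\kappa}\Big(\kappa C_0+\frac1{4\pi}\int_{S^2}\big(1-3(z\cdot e)^2\big)_+|z'|^{-\kappa}\,dS\Big).
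\]
As $\kappa\to0$, $m_\kappa\to2\int_0^{1/\sqrt3}(1-3c^2)\,dc=4/(3\sqrt3)<0.8$. We fix $\kappa$ so that
\begin{equation}\label{eq:kappa}
m_\kappa\le9/10.
\end{equation}
The second bound in \eqref{eq:v2} follows for small $\alpha$.
\end{proof}

\subsection{Closing the bootstrap}

\begin{proof}[Proof of Theorem \ref{thm:C}]
We show that \eqref{eq:boot} on $[0,t_1]$ implies the stronger bounds
\begin{equation}\label{eq:improved}
P=0\ \text{ for }r\ge\tfrac13,\qquad H\le\tfrac32,\qquad|H-1|\le\tfrac\vartheta2\ \text{ for }s\ge s_0-1,\ \tfrac\vartheta2\le\theta\le\tfrac2\vartheta.
\end{equation}

\medskip\noindent\textit{Step 1.} By \eqref{eq:strong}, $\nabla u\in L^1_tL^\infty_x$ on $[0,t_1]$, so the flow is well defined. It preserves the axis. Consider a trajectory off the axis that stays in $\{r\le1/2\}$ during $[t_0,t]\subset[0,t_1]$. We evaluate all functions along it and denote the total time derivative by a dot. Let
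\[
b(t'):=\int_{t'}^ta\,dt'',\qquad\text{so that }b\ge-C\alpha.
\]
We have $|w|\le2g\delta$ and $|w'|\le g\xi$. By Lemma \ref{lem:vel},
\begin{equation}\label{eq:sdot}
\dot s=a\,x_3^2/r^2+O(\Phi+g),\qquad\dot\theta/\theta=a+O\big(\Phi(1+\theta^{-\kappa})+g\big).
\end{equation}
In particular $|\dot s|\lesssim I+g$. Lemma \ref{lem:coef} then gives
\begin{equation}\label{eq:Ldot}
\dot\Lambda=a+O(\Phi+g),\qquad\frac d{dt'}\log(\psi e^{\kappa b})\ge\frac I6-p-g.
\end{equation}
Multiply the second inequality by $\psi e^{\kappa b}$ and integrate, using the integrating factor $\exp\int(p+g)$. Since $\psi I=\Phi$ and $b(t)=0$, we obtain
\begin{equation}\label{eq:small}
\int_{t_0}^t\Phi\,dt'\lesssim\int_{t_0}^t\Phi e^{\kappa b}\,dt'\lesssim\psi(t)\lesssim\alpha.
\end{equation}

Next, $\dot P=-\gamma P\dv u$, and $\Pi$ is a constant multiple of $\delta^{\alpha+\kappa}\xi^{-\kappa}e^{p\Lambda}$. By \eqref{eq:v1} and \eqref{eq:Ldot},
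\begin{equation}\label{eq:Hdot}
\dot H=\Big(-\frac{\gamma P}\nu+\kappa\frac{v\cdot e}\xi+O(\Phi+g)\Big)H.
\end{equation}
The terms containing $a$ cancel because $p=\gamma+\kappa+\alpha$.

\medskip\noindent\textit{Step 2.} By \eqref{eq:sdot}, $\dot s\ge-C(\alpha+\Phi+g)$. In view of \eqref{eq:g} and \eqref{eq:small}, a trajectory starting in $\{r\le1/4\}$ stays in $\{r<1/3\}$. This is the first assertion of \eqref{eq:improved}.

Whenever $H\ge1$ we have $\gamma P\ge\Pi$. Then \eqref{eq:v2} and \eqref{eq:Hdot} give $\dot H\le C(\Phi+g)H$. Since $H\le1$ initially, $H\le e^{C\alpha}\le3/2$.

\medskip\noindent\textit{Step 3.} Take a point at time $t$ with $s(t)\ge s_0-1$ and $\vartheta/2\le\theta(t)\le2/\vartheta$. Follow its trajectory backward as long as $r\le1/2$. By \eqref{eq:Ldot}, \eqref{eq:c1} and \eqref{eq:sdot},
\[
b(t')\le\frac{22\alpha}{9\gamma}s(t)+C\alpha,\qquad s(t')\ge s(t)-b(t')-C\alpha\ge(1-C\alpha)s(t).
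\]
Since $s(t)\ge3$, the trajectory remains in $\{r\le1/8\}$ down to $t'=0$.

The function $y=(\theta e^b)^\kappa$ satisfies $|\dot y|\lesssim(\Phi+g)y+\Phi e^{\kappa b}$, and $y(t)\ge(\vartheta/2)^\kappa$. By \eqref{eq:small} and Gr\"onwall's inequality,
\begin{equation}\label{eq:theta}
\theta(t')=(1+O(\alpha))\,\theta(t)e^{-b(t')}.
\end{equation}
Because $22/9<5/2$, this implies
\[
\frac4\vartheta\ge\theta(0)\ge\frac\vartheta4\exp\Big(-\frac{22\alpha}{9\gamma}s(t)\Big)\ge\frac\vartheta4\,r(0)^\beta.
\]
By \eqref{eq:zeta}, $H(0)=1$ on this trajectory. By \eqref{eq:theta}, $\Phi\theta^{-\kappa}\lesssim\Phi e^{\kappa b}$. Hence the bracket in \eqref{eq:Hdot} is $O(\Phi e^{\kappa b}+g)$, and \eqref{eq:small} gives $H(t)=1+O(\alpha)$. This proves \eqref{eq:improved}.

\medskip\noindent\textit{Step 4.} The bounds \eqref{eq:improved} hold at $t=0$, and \eqref{eq:boot} is a closed condition in time. It remains to check that \eqref{eq:improved} at one time implies \eqref{eq:boot} slightly later, uniformly down to $r=0$.

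On a compact subinterval of $[0,T^*)$, $P$ is uniformly H\"older continuous. Moreover $P(t,0)=0$, since the origin is fixed by the flow. Thus $a$ and $\partial_s\Lambda$ are bounded on this subinterval. The quantities $|u|/\delta$, $|u'|/\xi$ and $|\dv u|$ are at most $C\|\nabla u\|_\infty$. Therefore $|\dot s|$, $|\dot\theta|/\theta$ and $|\dot H|/H$ (where $H>0$) are bounded, on all trajectories, by one integrable function of time. This gives the required openness.

We conclude that \eqref{eq:boot} holds for every $t_1<\min(T^*,3)$. By Lemma \ref{lem:coef}, $T^*\le5/2$. The bound on $\|u\|_{W^{1,4}}$ is part of Lemma \ref{lem:inertia}. Rescaling completes the proof.
\end{proof}

\appendix
\section{Appendix: the inertial term}\label{sec:app}

Let $(\rho,u)$ be a strong solution of \eqref{eq:eps}, and put
\[
Y:=\eps\int\rho|\dot u|^2,\qquad E:=\tfrac12\cB(u,u)-\int P\dv u.
\]
We use Hoff's two inequalities \cite{H1},
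\begin{equation}\label{eq:hoff}
E'+Y\lesssim\|\nabla u\|_3^3+\|P\|_3^3,\qquad Y'+\mu\|\nabla\dot u\|_2^2\lesssim\|\nabla u\|_4^4+\|P\|_4^4,
\end{equation}
whose constants do not depend on $\eps$; see \cite{SWZ} for strong solutions with the no-slip condition. The first is the computation \eqref{eq:first} with $b=V=u$ and $Q=P$. For the second, apply $\partial_t+\dv(\,\cdot\otimes u)$ to the momentum equation. This gives
\[
\eps\big(\partial_t(\rho\dot u)+\dv(\rho\dot u\otimes u)\big)=\cL\dot u+\dv F,\qquad|F|\lesssim|\nabla u|^2+P|\nabla u|,
\]
which is tested with $\dot u\in L^2_tH^1_0$.

\begin{lemma}\label{lem:inertia}
Let $t_1<\min(T^*,3)$, and suppose that $\|P\|_{12}\le M$ on $[0,t_1]$. If $\eps\le\eps_0(M)$, then
\[
\int_0^{t_1}\|\nabla w\|_\infty\,dt\lesssim_M\eps^{1/2},\qquad\|\nabla u(t)\|_4\lesssim_M1+(\eps/t)^{1/2}.
\]
\end{lemma}

\begin{proof}
We have $\|\rho\|_{12}\lesssim1$ and $G=\eps\rho\dot u$. By the H\"older and Sobolev inequalities and \eqref{eq:split},
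\begin{equation}\label{eq:G}
\|G\|_{12/7}\lesssim(\eps Y)^{1/2},\qquad\|G\|_4\lesssim\eps\|\nabla\dot u\|_2,\qquad\|\nabla u\|_4\lesssim1+(\eps Y)^{1/2}.
\end{equation}
Since $\|\nabla u\|_3^3\le\|\nabla u\|_2\|\nabla u\|_4^2$, the first inequality in \eqref{eq:hoff} becomes
\[
E'+Y\le C+C\|\nabla u\|_2(1+\eps Y).
\]
Here $E(0)=0$ and $E\ge c\|\nabla u\|_2^2-C$. As long as $C\eps\|\nabla u\|_2\le1/2$, Gr\"onwall's inequality gives $\|\nabla u\|_2^2+\int_0^tY\lesssim1$. For small $\eps$, continuity extends this bound to $[0,t_1]$.

The second inequality in \eqref{eq:hoff} gives
\[
(tY)'+\mu t\|\nabla\dot u\|_2^2\le Y+C+C\eps^2Y\cdot tY.
\]
By \eqref{eq:strong}, $Y$ is bounded near $t=0$. Hence $tY+\int_0^{t_1}t\|\nabla\dot u\|_2^2\,dt\lesssim1$. With \eqref{eq:G}, this proves the bound on $\|\nabla u\|_4$.

Finally, $\|\nabla w\|_\infty\lesssim\|G\|_{7/2}\le\|G\|_{12/7}^{1-\sigma}\|G\|_4^\sigma$, where $\sigma=25/28$. By H\"older's inequality,
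\[
\int_0^{t_1}\|\nabla w\|_\infty\,dt\lesssim\eps^{1/2}\Big(\int_0^{t_1}Y\,dt\Big)^{\frac{1-\sigma}2}\Big(\int_0^{t_1}t\|\nabla\dot u\|_2^2\,dt\Big)^{\frac\sigma2}\Big(\int_0^3t^{-\sigma}\,dt\Big)^{\frac12}\lesssim\eps^{1/2}.\qedhere
\]
\end{proof}

\begin{thebibliography}{99}
\bibitem{ADN} S. Agmon, A. Douglis and L. Nirenberg, \emph{Estimates near the boundary for solutions of elliptic partial differential equations satisfying general boundary conditions II}, Comm. Pure Appl. Math. \textbf{17} (1964).
\bibitem{BC} H. Bahouri and J.-Y. Chemin, \emph{\'Equations de transport relatives \`a des champs de vecteurs non-lipschitziens et m\'ecanique des fluides}, Arch. Rational Mech. Anal. \textbf{127} (1994).
\bibitem{BCG} T. Buckmaster, G. Cao-Labora and J. G\'omez-Serrano, \emph{Smooth imploding solutions for 3D compressible fluids}, Forum Math. Pi \textbf{13} (2025).
\bibitem{CL} G. Cai and J. Li, \emph{Existence and exponential growth of global classical solutions to the compressible Navier--Stokes equations with slip boundary conditions in 3D bounded domains}, Indiana Univ. Math. J. \textbf{72} (2023).
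\bibitem{CCK} Y. Cho, H. J. Choe and H. Kim, \emph{Unique solvability of the initial boundary value problems for compressible viscous fluids}, J. Math. Pures Appl. \textbf{83} (2004).
\bibitem{Ch} J. Choi, \emph{Well-posedness threshold of the 2D Euler equations in H\"older spaces on infinite sectors}, arXiv:2610.26315 (2026).
\bibitem{CDSV} T. Crin-Barat, N. De Nitti, S. \v Skondri\'c and A. Violini, \emph{Regularity aspects of Leray--Hopf solutions to the 2D inhomogeneous Navier--Stokes system and applications to weak-strong uniqueness}, preprint (2024).
\bibitem{DM} R. Danchin and P. B. Mucha, \emph{Compressible Navier--Stokes equations with ripped density}, Comm. Pure Appl. Math. \textbf{76} (2023).
\bibitem{De} B. Desjardins, \emph{Regularity of weak solutions of the compressible isentropic Navier--Stokes equations}, Comm. Partial Differential Equations \textbf{22} (1997).
\bibitem{E} T. M. Elgindi, \emph{Finite-time singularity formation for $C^{1,\alpha}$ solutions to the incompressible Euler equations on $\R^3$}, Ann. of Math. \textbf{194} (2021).
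\bibitem{EJ} T. M. Elgindi and I.-J. Jeong, \emph{On singular vortex patches, I: Well-posedness results}, Mem. Amer. Math. Soc. \textbf{283} (2023).
\bibitem{EM} T. M. Elgindi and N. Masmoudi, \emph{$L^\infty$ ill-posedness for a class of equations arising in hydrodynamics}, Arch. Ration. Mech. Anal. \textbf{235} (2020).
\bibitem{FL} X. Fan and J. Li, \emph{Global classical solutions to 3D compressible Navier--Stokes system with vacuum in bounded domains under non-slip boundary conditions}, preprint (2021).
\bibitem{F} E. Feireisl, \emph{Dynamics of viscous compressible fluids}, Oxford University Press, 2004.
\bibitem{H1} D. Hoff, \emph{Global solutions of the Navier--Stokes equations for multidimensional compressible flow with discontinuous initial data}, J. Differential Equations \textbf{120} (1995).
\bibitem{H2} D. Hoff, \emph{Compressible flow in a half-space with Navier boundary conditions}, J. Math. Fluid Mech. \textbf{7} (2005).
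\bibitem{HLX} X. Huang, J. Li and Z. Xin, \emph{Global well-posedness of classical solutions with large oscillations and vacuum to the three-dimensional isentropic compressible Navier--Stokes equations}, Comm. Pure Appl. Math. \textbf{65} (2012).
\bibitem{KS} A. Kiselev and V. \v Sver\'ak, \emph{Small scale creation for solutions of the incompressible two-dimensional Euler equation}, Ann. of Math. \textbf{180} (2014).
\bibitem{L} P.-L. Lions, \emph{Mathematical topics in fluid mechanics, Vol. 2: Compressible models}, Oxford University Press, 1998.
\bibitem{MN} A. Matsumura and T. Nishida, \emph{Initial boundary value problems for the equations of motion of compressible viscous and heat-conductive fluids}, Comm. Math. Phys. \textbf{89} (1983).
\bibitem{MRRS} F. Merle, P. Rapha\"el, I. Rodnianski and J. Szeftel, \emph{On the implosion of a compressible fluid II: Singularity formation}, Ann. of Math. \textbf{196} (2022).
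\bibitem{Pe} M. Perepelitsa, \emph{Weak solutions of the Navier--Stokes equations for compressible flows in a half-space with no-slip boundary conditions}, Arch. Ration. Mech. Anal. \textbf{212} (2014).
\bibitem{SWZ} Y. Sun, C. Wang and Z. Zhang, \emph{A Beale--Kato--Majda blow-up criterion for the 3-D compressible Navier--Stokes equations}, J. Math. Pures Appl. \textbf{95} (2011).
\bibitem{V} V. A. Va\u\i gant, \emph{An example of nonexistence globally in time of a solution of the Navier--Stokes equations for a compressible viscous barotropic fluid}, Dokl. Akad. Nauk \textbf{339} (1994).
\bibitem{X} Z. Xin, \emph{Blowup of smooth solutions to the compressible Navier--Stokes equation with compact density}, Comm. Pure Appl. Math. \textbf{51} (1998).
\end{thebibliography}
\end{document}
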